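\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Dom{\operatorname{Dom}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\re{\operatorname{Re}}
\newcommand\bA{\mathbf{A}}

\begin{document}

\title{Riesz transforms under bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Riesz transform $dL^{-1/2}$, where $L$ is obtained from the Laplacian of a complete weighted manifold of nonnegative Ricci curvature by inserting measurable coefficients with ellipticity bounds $K^{-1}$ and $K$. We show that the sharp upper threshold for $L^p$ boundedness in this class is $2K/(K-1)$, in every dimension $n\ge 2$. At the threshold the transform is of restricted weak type, and it may be unbounded. The constants do not depend on the manifold or its dimension, and no doubling condition is assumed.

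The extremal example is a flat cone. Its behaviour is that of a one-dimensional operator with an inverse square potential, of the kind studied by Hassell and Sikora. Thus a single one-dimensional model decides the problem for the whole class.

We obtain the same exponent for the Hodge projector, where we can allow complex coefficients and a spectral lower bound on the Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

We use an obstacle problem for one-forms, together with a first order differential inequality, to find the exact effect of a bounded change of metric and measure on the Riesz transform. On a manifold of nonnegative Ricci curvature this transform is bounded on $L^r$ for all $1<r<\infty$, by a theorem of Bakry \cite{Ba}. A bi-Lipschitz change of metric can destroy that conclusion, and we ask how much of the range must survive.

Hassell and Sikora \cite{HS} computed the range of boundedness for several one-dimensional models, and proposed that such models should decide the multidimensional problem. We show that this is so for all operators which are uniformly elliptic with respect to a structure of nonnegative Ricci curvature: an inverse square model is the worst case, whatever the dimension. Here are three consequences, proved in Section~\ref{gen}.

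\begin{itemize}
\item On the graph of a function with gradient bounded by $\ell$, over any complete manifold of nonnegative Ricci curvature, the Riesz transform is bounded on $L^r$ for $2\le r<2/(1-(1+\ell^2)^{-1/2})$.
\item If a smooth log-concave measure on $\R^n$, for instance a Gaussian, is multiplied by $e^{\omega}$ with $|\omega|\le\delta$, then the Riesz transform of the new measure is bounded on $L^r$ for $2\le r<2/(1-e^{-\delta})$. The bound is independent of $n$.
\item Weak solutions of $\operatorname{div}A\nabla u=0$ in an open subset of $\R^n$, with $K^{-1}\le A\le K$ and $K>1$, have gradient locally in weak $L^{2K/(K-1)}$.
\end{itemize}

To state the main result, let $(M,g)$ be a complete connected Riemannian manifold without boundary, with measure $\mu=e^{-W}\mathrm{vol}$, where $W$ is smooth. Put $\Ric_\mu=\Ric+\operatorname{Hess}W$. Let $A$ be a measurable field of real symmetric endomorphisms of $T^*M$, and let $b$ be a measurable function, with
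\begin{equation}\label{ell}
K^{-1}\le A\le K,\qquad \beta^{-1}\le b\le\beta .
\end{equation}
We consider $L=b^{-1}d^*Ad$, where $d^*$ is the adjoint of $d$ with respect to $\mu$. The Laplacian of any weighted structure quasi-isometric to $(g,\mu)$ has this form. Set
$$
p_K=\frac{2K}{K-1},\qquad p_1=\infty .
$$

\begin{theorem}\label{mr}
Suppose that $\Ric_\mu\ge0$, and let $L$ be as above.
\begin{enumerate}
\item[(i)] The Riesz transform $dL^{-1/2}$ is bounded on $L^r$ for $2\le r<p_K$, with a bound depending only on $r$, $K$ and $\beta$.
\item[(ii)] If $K>1$, it maps $L^{p_K,1}$ to $L^{p_K,\infty}$, with a bound depending only on $K$ and $\beta$.
\item[(iii)] For every $K>1$ and $n\ge2$ there is a smooth such $L$ on $\R^n$, the Laplace--Beltrami operator of a complete metric, whose Riesz transform is unbounded on $L^r$ for all $r\ge p_K$.
\end{enumerate}
\end{theorem}

The metric in (iii) is the product of $\R^{n-2}$ with a smoothed cone of total angle $2\pi K$. On the first angular mode of the cone, the Laplacian is $-\partial_t^2-t^{-1}\partial_t+K^{-2}t^{-2}$. For the potential $c/t^2$ in dimension $d>2$, the upper threshold found in \cite[Section 6.1]{HS} is
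$$
\frac{d}{\frac d2-\sqrt{(\frac d2-1)^2+c}}
$$
when the denominator is positive. At $d=2$, $c=K^{-2}$, this expression equals $p_K$.

The question of which complete manifolds have a bounded Riesz transform goes back to Strichartz \cite{Str}. The range $1<r\le2$ was recently settled for all complete manifolds by Chen, Jiang, Li and Li \cite{CJLL}. So for a Laplace--Beltrami operator covered by Theorem~\ref{mr}, we have boundedness on the whole interval $(1,p_K)$. For $r>2$ the answer depends on the geometry, as the cones of \cite{Li} show. Sufficient conditions in terms of the heat semigroup are given in \cite{ACDH} and, without doubling, in \cite{CDLY}. Perturbations of the metric that decay at infinity are treated in \cite{CDu, JL}.

For general bounded perturbations, the closest result is that of Auscher and Coulhon \cite{AC}. Under doubling and the Poincar\'e inequality they obtain boundedness for $r<2+\varepsilon$, with an unspecified $\varepsilon>0$ depending on the constants in these hypotheses. They also relate the Riesz transform to the Hodge projector; see \cite{Sh} for the Euclidean case. The number $p_K$ first appeared in an example of Meyers \cite{Me}. In the plane it is the exact integrability exponent for gradients of solutions, by Astala's area distortion theorem \cite{As, LN}, whose proof is complex analytic. The corresponding problem in $\R^n$ is discussed in \cite{IS}.

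Our method has three sources. The use of an obstacle problem in place of the Calder\'on--Zygmund decomposition is due to Ouyang, Spector and Stockdale \cite{OSS}, and was brought to manifolds in \cite{CJLL}; we apply it to the Hodge Laplacian. The inequality it yields, Proposition~\ref{level}, is a div-curl form of an inequality for \v Sver\'ak's function \cite{Sv}, which Baernstein and Montgomery-Smith \cite{BM} conjectured in the plane and related to Burkholder's function. The passage from a level set inequality to higher integrability follows Gehring \cite{Ge}.

When $M=\R^n$, Corollary~\ref{refl} gives, on one-forms, the norm bound conjectured in \cite{Iw, IM}. That case needs little beyond the idea of \cite{OSS} and may well have been observed by others. We claim no priority for it, or for the Euclidean gradient estimates below the endpoint that follow from it. The purpose of this paper is the sharp theorem for Riesz transforms, with its endpoint and its dimension-free constants, under a curvature hypothesis alone.

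%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The operators}\label{ops}

Unless we say otherwise, adjoints and inner products are taken with respect to $\mu$. We write $\Delta=d^*d\ge0$, and $W^{1,2}$ is the completion of $C_c^\infty(M)$ in the usual norm.

\subsection{The curvature condition}
Let $\kappa\ge0$. We say that $M$ satisfies $(C_\kappa)$ if there is a smooth function $\sigma>0$ such that
\begin{equation*}
\rho:=\kappa+\frac{\Delta\sigma}{\sigma}\ge0\qquad\text{and}\qquad \Ric_\mu\ge-\rho. \tag{$C_\kappa$}
\end{equation*}
If $\Ric_\mu\ge-\kappa$ we may take $\sigma=1$, and the reader interested only in Theorem~\ref{mr} can do so throughout. Condition $(C_\kappa)$ implies $(C_{\kappa'})$ for all $\kappa'>\kappa$, with the same $\sigma$. This lets us work with $\kappa>0$ and reach $\kappa=0$ by a limit.

For a section $F$ of a Hermitian bundle we put
$$
[F]=|F|/\sigma,\qquad \nu=\sigma^2\mu,\qquad \|F\|_{r;\sigma}=\big\|[F]\big\|_{L^r(\nu)},
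$$
and we define the Lorentz norms $\|F\|_{r,q;\sigma}$ in the same way. Note that $\|F\|_{2;\sigma}=\|F\|_2$. On $L^{r,\infty}(\nu)$ we use the norm $\sup_Z\nu(Z)^{-1/r'}\int_Z[F]\,d\nu$. With this choice, all the norms on the left sides of our estimates are lower semicontinuous under weak convergence in $L^2$.

\subsection{The operators $D$ and $\Box$}
Let $\kappa>0$, and let $\mathcal V$ be the direct sum of $T^*M\otimes\C$ and the trivial line bundle. Define
$$
Du=(du,\sqrt\kappa\,u),\qquad \Box=(dd^*+d^*d+\kappa)\oplus(\Delta+\kappa).
$$
Since $M$ is complete, $\Box$ is essentially self-adjoint on $C_c^\infty$; see \cite{Ch, Ba}. Clearly $\Box\ge\kappa$. The Bochner formula reads
$$
\Box=\nabla^*\nabla+\mathcal R,\qquad \mathcal R=(\Ric_\mu+\kappa)\oplus\kappa,
$$
so $(C_\kappa)$ says precisely that $\mathcal R+\Delta\sigma/\sigma\ge0$.

The operator $D\colon W^{1,2}\to L^2(\mathcal V)$ is injective with closed range. Let $P$ be the orthogonal projection onto $\Ran D$, and define the bounded map $J\colon L^2(\mathcal V)\to W^{1,2}$ by $DJ=P$. On compactly supported smooth sections we have $D^*\Box=D^*DD^*$, so $\Box U-DD^*U$ is orthogonal to $\Ran D$. By essential self-adjointness it follows that
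\begin{equation}\label{local}
J\Box U=D^*U,\qquad P\Box U=DD^*U,\qquad U\in\Dom\Box .
\end{equation}

\subsection{The operators $\Pi_A$}
Let $A$ be a measurable field of complex endomorphisms of $T^*M\otimes\C$. We say that $A$ has \emph{distortion at most $K$} if
\begin{equation}\label{dist}
|(I-A)\xi|\le k\,|(I+A)\xi|\quad\text{for all }\xi,\qquad k=\frac{K-1}{K+1}.
\end{equation}
Such an $A$ is bounded and uniformly accretive, and $A^*$ also satisfies \eqref{dist}. For real symmetric $A$ the condition is $K^{-1}\le A\le K$. The field $\bA=A\oplus1$ on $\mathcal V$ satisfies \eqref{dist} as well.

For $\kappa>0$ and $F\in L^2(\mathcal V)$, the Lax--Milgram lemma gives a unique $E\in\Ran D$ such that $\bA E-F$ is orthogonal to $\Ran D$. We write $E=\Pi_AF$. For $\kappa=0$ we define $\Pi_A$ on one-forms in the same way, with $A$ in place of $\bA$ and the closure of $dW^{1,2}$ in place of $\Ran D$. In that case $\Pi_A=d(d^*Ad)^{-1}d^*$, and the Hodge projector of $L$ is $\Pi_AA$.

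\subsection{The operators $L$ and $H$}\label{LH}
Suppose that $A$ and $b$ are real and satisfy \eqref{ell}, with $A$ symmetric, and put $m=b\mu$. Then $L$ and $H=L+\kappa/b$ are the self-adjoint operators on $L^2(m)$ given by the forms $\langle A\,du,dv\rangle$ and $\langle\bA Du,Dv\rangle$ on $W^{1,2}$. Both are Dirichlet forms. Hence $e^{-tL}$, $e^{-tH}$ and, by subordination, $e^{-tH^{1/2}}$ are contractions on every $L^r(m)$. We regard $dL^{-1/2}$ as an operator on the orthogonal complement of $\ker L$; this kernel contains at most the constants.

Duhamel's formula gives $\|e^{-tL}-e^{-tH}\|_{r\to r}\le\min(2,t\kappa\beta)$. We insert this in
\begin{equation}\label{sqrt}
L^{1/2}u=\frac1{2\sqrt\pi}\int_0^\infty(u-e^{-tL}u)\,t^{-3/2}\,dt
\end{equation}
and in the same formula for $H$. We obtain, for $u\in W^{1,2}$ and $1\le r\le\infty$,
\begin{equation}\label{diff}
\|H^{1/2}u-L^{1/2}u\|_{L^r(m)}\le C\sqrt{\kappa\beta}\,\|u\|_{L^r(m)} .
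\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An obstacle problem for one-forms}\label{obst}

Throughout this section we assume $(C_\kappa)$ with $\kappa>0$.

\subsection{Positivity}
For $\eta>0$ put
$$
\psi_\eta(U)=\frac{U}{\sqrt{[U]^2+\eta^2}} .
$$
In each fibre, viewed as a real vector space, the differential of $\psi_\eta$ is symmetric with eigenvalues in $[0,1/\eta]$. The following form of Kato's inequality is the only place where curvature enters.

\begin{lemma}\label{pos}
We have $\re\langle\Box U,\psi_\eta(U)\rangle\ge0$ for all $U\in\Dom\Box$.
\end{lemma}

\begin{proof}
The map $\psi_\eta$ is Lipschitz on $L^2$, so it suffices to treat $U\in C_c^\infty$. Write $U=\sigma V$ and $\psi_\eta(U)=\sigma V/\gamma$, where $\gamma=(|V|^2+\eta^2)^{1/2}$. Integration by parts gives
$$
\langle\Box U,\psi_\eta(U)\rangle=\int\big\langle\nabla V,\nabla(V/\gamma)\big\rangle\,d\nu+\int\gamma^{-1}\Big\langle\Big(\mathcal R+\frac{\Delta\sigma}\sigma\Big)V,V\Big\rangle\,d\nu .
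$$
The second integrand is nonnegative by $(C_\kappa)$. The real part of the first is
$$
\gamma^{-1}|\nabla V|^2-\gamma^{-3}\big|\re\langle\nabla V,V\rangle\big|^2,
$$
which is nonnegative because $|V|\le\gamma$.
\end{proof}

\subsection{The decomposition}

\begin{lemma}\label{dec}
Let $F\in L^2(\mathcal V)$ and $\lambda>0$. There are a section $G\in L^2(\mathcal V)$ and a set $\Omega$ with $\nu(\Omega)<\infty$ such that
\begin{enumerate}
\item[(i)] $[G]\le\lambda$ almost everywhere, with equality on $\Omega$;
\item[(ii)] $\lambda\,\nu(\Omega)\le\int_\Omega[F]\,d\nu$;
\item[(iii)] $G=F$, $JG=JF$ and $PG=PF$ almost everywhere outside $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eta>0$ and let $a=\lambda/\eta$. The map $U\mapsto aU-\lambda\psi_\eta(U)$ has Lipschitz constant at most $a$, and $\|(\Box+a)^{-1}\|\le(a+\kappa)^{-1}$. Hence
$$
U\mapsto(\Box+a)^{-1}\big(F+aU-\lambda\psi_\eta(U)\big)
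$$
is a strict contraction of $L^2$. Its fixed point $U_\eta\in\Dom\Box$ satisfies
$$
\Box U_\eta+G_\eta=F,\qquad G_\eta=\lambda\psi_\eta(U_\eta),\qquad [G_\eta]\le\lambda .
$$
Pairing with $G_\eta$ and using Lemma~\ref{pos}, we get $\|G_\eta\|_2\le\|F\|_2$. So $U_\eta$ is bounded in $\Dom\Box$, and hence in $W^{2,2}_{\rm loc}$. Along a sequence $\eta\to0$, we have $G_\eta\to G$ weakly in $L^2$, and $U_\eta\to U$ weakly in $\Dom\Box$ and almost everywhere. Then
$$
F=G+\Box U,\qquad [G]\le\lambda,\qquad G=\lambda U/[U]\ \text{ on }\ \Omega:=\{U\ne0\}.
$$
This proves (i), and $\nu(\Omega)<\infty$ because $G\in L^2$.

Next pair the equation $F=G+\Box U$ with $\psi_\eta(U)$. Lemma~\ref{pos} gives
$$
\lambda\int_\Omega\frac{[U]}{\sqrt{[U]^2+\eta^2}}\,d\nu\le\re\langle F,\psi_\eta(U)\rangle\le\int_\Omega[F]\,d\nu,
$$
and (ii) follows as $\eta\to0$.

Finally, $U\in W^{2,2}_{\rm loc}$, so its derivatives of order at most two vanish almost everywhere on $\{U=0\}$. Thus $\Box U$, $D^*U$ and $DD^*U$ vanish almost everywhere outside $\Omega$. By \eqref{local}, this is (iii).
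\end{proof}

\subsection{A level set inequality}
Let $E\in\Ran D$, and let $B\in L^2(\mathcal V)$ be orthogonal to $\Ran D$. Put
\begin{equation}\label{XY}
X=[E-B],\qquad Y=[E+B],\qquad s=X+Y .
\end{equation}
By orthogonality, $\int X^2\,d\nu=\int Y^2\,d\nu$.

\begin{proposition}\label{level}
For every $\lambda>0$,
\begin{equation}\label{lev}
\int(s-\lambda)_+\,(Y-X-\lambda)\,d\nu\le0 .
\end{equation}
Moreover, if $r>2$ and $s\in L^r(\nu)$, then
\begin{equation}\label{int}
r\int(Y-X)\,s^{r-1}\,d\nu\le(r-2)\int s^r\,d\nu .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{dec} to $F=E+B$. The reflection $S=2P-I$ is an isometry of $L^2$, and $SF=E-B$. Outside $\Omega$ we have $G=F$ and $SG=SF$. Therefore
$$
\int_{\Omega^c}X^2\,d\nu\le\|SG\|_2^2=\|G\|_2^2=\int_{\Omega^c}Y^2\,d\nu+\lambda^2\nu(\Omega).
$$
Since $X$ and $Y$ have the same $L^2(\nu)$ norm, this and Lemma~\ref{dec}(ii) give
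$$
\int_\Omega(Y^2-X^2)\,d\nu\le\lambda^2\nu(\Omega)\le\int_\Omega(2\lambda Y-\lambda^2)\,d\nu .
$$
In other words $\int_\Omega Q\,d\nu\le0$, where
$$
Q=(Y-\lambda)^2-X^2=(s-\lambda)(Y-X-\lambda).
$$
On $\Omega\cap\{s\le\lambda\}$ both factors are nonpositive, so $Q\ge0$. On $\Omega^c\cap\{s>\lambda\}$ we have $Y=[G]\le\lambda$, so $Q\le0$. Hence
$$
\int_{\{s>\lambda\}}Q\,d\nu\le\int_\Omega Q\,d\nu\le0,
$$
which is \eqref{lev}.

To obtain \eqref{int}, multiply \eqref{lev} by $\lambda^{r-3}$, integrate over $\lambda>0$, and use
$$
\int_0^s\lambda^{r-3}(s-\lambda)(\tau-\lambda)\,d\lambda=\frac{\tau s^{r-1}}{(r-1)(r-2)}-\frac{s^r}{r(r-1)}
$$
with $\tau=Y-X$. Fubini's theorem applies because $|\tau|\le s$ and $s\in L^r(\nu)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hodge projectors}\label{hodge}

In this section $A$ may be complex, and $\sigma$ need not be bounded.

\begin{theorem}\label{hp}
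Assume $(C_\kappa)$ for some $\kappa\ge0$. Let $A$ have distortion at most $K$, and write $p=p_K$. Then for $F\in L^2$ and $2\le r<p$,
\begin{equation}\label{strong}
\|\Pi_AF\|_{r;\sigma}\le\frac12\Big(\frac1r-\frac1p\Big)^{-1}\|F\|_{r;\sigma}.
\end{equation}
If $K>1$, then also
\begin{equation}\label{weak}
\|\Pi_AF\|_{p,\infty;\sigma}\le C(K)\,\|F\|_{p,1;\sigma}.
\end{equation}
\end{theorem}

\begin{proof}
The case $K=1$ of \eqref{strong} follows by letting $K\to1$, so we take $K>1$.

\textbf{Case $\kappa>0$.} Put $E=\Pi_AF$ and $B=\bA E-F$, and use the notation \eqref{XY}. Note that $[E]\le s/2$. We have
$$
E-B=(I-\bA)E+F,\qquad E+B=(I+\bA)E-F,
$$
so \eqref{dist} gives $X\le kY+(1+k)[F]$. Since $X$ and $Y$ have equal $L^2(\nu)$ norms, it follows that
\begin{equation}\label{L2}
\|s\|_{L^2(\nu)}\le2K\|F\|_2 .
\end{equation}
This proves \eqref{strong} for $r=2$, as $\frac12-\frac1p=\frac1{2K}$. The same pointwise inequality can be rewritten as
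\begin{equation}\label{ptw}
Y-X\ge\frac sK-2[F].
\end{equation}

Suppose first that $[F]\le1$. Let
$$
\Phi(\lambda)=\int(s-\lambda)_+^2\,d\nu,\qquad\text{so that}\qquad\Phi'(\lambda)=-2\int(s-\lambda)_+\,d\nu
$$
for $\lambda>0$. By \eqref{ptw},
$$
K(Y-X-\lambda)\ge(s-\lambda)-(K-1)\lambda-2K .
$$
We insert this in \eqref{lev}. Since $K-1=2K/p$, the result is
$$
\Phi(\lambda)\le-K\Big(1+\frac\lambda p\Big)\Phi'(\lambda).
$$
As $p/K=p-2$, the function $(1+\lambda/p)^{p-2}\Phi(\lambda)$ is nonincreasing. With \eqref{L2} this gives
\begin{equation}\label{tail}
\nu\{s>2\lambda\}\le\lambda^{-2}\Phi(\lambda)\le4K^2p^{p-2}\lambda^{-p}\|F\|_2^2 .
\end{equation}

In particular, if $[F]\le1_Z$ then $\|\Pi_AF\|_{p,\infty;\sigma}\le C(K)\nu(Z)^{1/p}$. We split a general $F$ along the sets $Z_j=\{2^{j-1}<[F]\le2^j\}$. Since $\sum_j2^j\nu(Z_j)^{1/p}\le C\|F\|_{p,1;\sigma}$, we obtain \eqref{weak}.

Now let $2<r<p$. If $[F]$ is bounded, then $s\in L^r(\nu)$ by \eqref{L2} and \eqref{tail}. So we may combine \eqref{int} with \eqref{ptw} to get
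$$
\Big(\frac rK-r+2\Big)\int s^r\,d\nu\le2r\int[F]\,s^{r-1}\,d\nu .
$$
The coefficient on the left equals $2(1-r/p)$, and H\"older's inequality gives \eqref{strong}. For general $F$ we truncate $[F]$ and pass to the limit in $L^2$.

\textbf{Case $\kappa=0$.} Let $F$ be a one-form in $L^2$. For each $\varepsilon>0$ apply the first case, with $\kappa=\varepsilon$, to the section $(F,0)$. The resulting functions $u_\varepsilon$ satisfy
$$
\langle A\,du_\varepsilon-F,dv\rangle+\varepsilon\langle u_\varepsilon,v\rangle=0,\qquad v\in W^{1,2},
$$
and $(du_\varepsilon,\sqrt\varepsilon\,u_\varepsilon)$ is bounded in $L^2$. Every weak limit point of $du_\varepsilon$ as $\varepsilon\to0$ therefore has the properties that define $\Pi_AF$. So $du_\varepsilon\to\Pi_AF$ weakly, and both estimates pass to the limit.
\end{proof}

\begin{remark}
Since $\Pi_A^*=\Pi_{A^*}$, the Hodge projector is bounded on the weighted $L^r$ spaces throughout the interval $2K/(K+1)<r<2K/(K-1)$.
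\end{remark}

\begin{remark}
Theorem~\ref{hp} applies to complete two-sided stable minimal hypersurfaces in Euclidean space. If $h$ is the second fundamental form, then $\Ric\ge-|h|^2$, and in the noncompact case stability provides a positive solution of $\Delta\sigma=|h|^2\sigma$ \cite{FS}. So $(C_0)$ holds.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Riesz transforms}\label{RT}

We now assume that $(C_\kappa)$ holds with $\Gamma^{-1}\le\sigma\le\Gamma$, and that $A$, $b$, $L$, $H$ are as in Section~\ref{LH}. The measures $\mu$, $\nu$ and $m$ are then comparable. Constants depend only on $K$, $\beta$, $\Gamma$ and the exponents involved.

We use the Marcinkiewicz theorem in the following form \cite[Ch.~V, Theorem 3.15]{SW}. A subadditive operator of restricted weak types $(r_0,r_0)$ and $(r_1,r_1)$ is bounded on $L^{r,q}$ whenever $r_0<r<r_1$ and $1\le q\le\infty$. For a linear map $T$ between sections, we apply this to $f\mapsto|T(fe)|$, where $e$ is an arbitrary measurable section of unit length. The rank of the bundle therefore plays no role.

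\subsection{The reverse inequality}
A bound for the Hodge projector does not by itself give a bound for the Riesz transform. This is shown by the models with $1<d<2$ in \cite{HS}. The missing ingredient is an upper bound for $H^{1/2}$ on $L^q$ with $q<2$. We begin with a lemma on functions of small support.

\begin{lemma}\label{supp}
If $v\in W^{1,2}$ vanishes almost everywhere outside a set $Z$ of finite measure, then
$$
\|H^{1/2}v\|_{L^1(m)}\le2\,m(Z)^{1/2}\,\|H^{1/2}v\|_{L^2(m)} .
$$
\end{lemma}

\begin{proof}
Let $v_t=e^{-tH^{1/2}}v$ and $w_t=(v-v_t)/t$. We have $v\in L^1(m)$ and $\|v_t\|_{L^1(m)}\le\|v\|_{L^1(m)}$. Hence
$$
\int_{Z^c}|w_t|\,dm=\frac1t\int_{Z^c}|v_t|\,dm\le\frac1t\int_Z(|v|-|v_t|)\,dm\le\int_Z|w_t|\,dm .
$$
So $\|w_t\|_{L^1(m)}\le2m(Z)^{1/2}\|w_t\|_{L^2(m)}$. Now $w_t\to H^{1/2}v$ in $L^2(m)$ as $t\to0$, and Fatou's lemma completes the proof.
\end{proof}

\begin{proposition}\label{rev}
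Let $\kappa>0$. The operator $T=H^{1/2}J$ is bounded on $L^q$ for $1<q\le2$. In particular, $\|H^{1/2}v\|_q\le C\|Dv\|_q$ for $v\in W^{1,2}$.
\end{proposition}

\begin{proof}
By ellipticity, $\|TF\|_2\le C\|DJF\|_2\le C\|F\|_2$. By interpolation it suffices to show that $|F|\le1_Z$, with $\mu(Z)<\infty$, implies $\|TF\|_q\le C\mu(Z)^{1/q}$ for each $1<q<2$.

For $j\ge1$ let $G_j$ and $\Omega_j$ be given by Lemma~\ref{dec} with $\lambda=2^{-j}$. Put $G_0=F$ and $\Omega_0=\emptyset$. By that lemma, $\int[G_j]\,d\nu\le\int[F]\,d\nu$, and hence
$$
\|G_j\|_2^2\le C2^{-j}\mu(Z),\qquad m(\Omega_j)\le C2^j\mu(Z).
$$
In particular $G_j\to0$ in $L^2$, so that
$$
TF=\sum_{j\ge0}H^{1/2}v_j,\qquad v_j=JG_j-JG_{j+1}.
$$
By Lemma~\ref{dec}(iii), $v_j$ vanishes outside $\Omega_j\cup\Omega_{j+1}$. The $L^2$ bound for $T$ and Lemma~\ref{supp} now give
$$
\|H^{1/2}v_j\|_2\le C2^{-j/2}\mu(Z)^{1/2},\qquad\|H^{1/2}v_j\|_1\le C\mu(Z).
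$$
By H\"older's inequality, $\|H^{1/2}v_j\|_q\le C2^{-j/q'}\mu(Z)^{1/q}$, and this is summable in $j$. The last assertion follows from $JDv=v$.
\end{proof}

\subsection{Boundedness}
The next theorem contains parts (i) and (ii) of Theorem~\ref{mr}.

\begin{theorem}\label{main}
Assume $(C_\kappa)$ for some $\kappa\ge0$, with $\Gamma^{-1}\le\sigma\le\Gamma$. Then $dH^{-1/2}$ is bounded on $L^r$ for $2\le r<p_K$. If $K>1$, it maps $L^{p_K,1}$ to $L^{p_K,\infty}$. The bounds depend only on $K$, $\beta$, $\Gamma$ and the exponent.
\end{theorem}

\begin{proof}
\textbf{Case $\kappa>0$.} Let $T^*$ be the adjoint of $T\colon L^2(\mathcal V,\mu)\to L^2(m)$. Given $f\in L^2$, put $u=H^{-1/2}f$. For every $v\in W^{1,2}$,
$$
\langle\bA Du,Dv\rangle=\langle f,H^{1/2}v\rangle_{L^2(m)}=\langle f,TDv\rangle_{L^2(m)}=\langle T^*f,Dv\rangle .
$$
This says that
$$
DH^{-1/2}=\Pi_AT^* .
$$
By Proposition~\ref{rev}, $T^*$ is bounded on $L^r$ for all $2\le r<\infty$. By interpolation it is also bounded on $L^{r,1}$ for $2<r<\infty$. Both assertions now follow from Theorem~\ref{hp}.

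\textbf{Case $\kappa=0$.} Here $H=L$. The first case applies to $H_\varepsilon=L+\varepsilon/b$, with constants independent of $\varepsilon>0$. If $f=L^{1/2}u$ with $u\in W^{1,2}$, then by \eqref{diff}
$$
\|dH_\varepsilon^{-1/2}f-du\|_2\le C\|L^{1/2}u-H_\varepsilon^{1/2}u\|_2\le C\sqrt\varepsilon\,\|u\|_2 .
$$
Such $f$ are dense in $(\ker L)^\perp$, and the operators $dH_\varepsilon^{-1/2}$ are uniformly bounded on $L^2$. So $dH_\varepsilon^{-1/2}f\to dL^{-1/2}f$ in $L^2$ for all $f\perp\ker L$, and the estimates pass to the limit.
\end{proof}

\subsection{Unboundedness}
We shall use the inequality
\begin{equation}\label{mom}
\|L^{1/2}u\|_r^2\le C\|u\|_r\|Lu\|_r,
\end{equation}
valid when $u\in\Dom L$ and $u,Lu\in L^r$. It follows from \eqref{sqrt} and the contractivity of $e^{-tL}$.

\begin{proof}[Proof of Theorem~\ref{mr}(iii)]
We use a smoothed form of the example in \cite{Me}. Write $\R^n=\R^2\times\R^{n-2}$, with polar coordinates $(t,\theta)$ on the first factor and coordinate $z$ on the second. Choose a smooth function $a(t)$ with $1\le a\le K$, equal to $1$ near $t=0$ and to $K$ for $t\ge1$. The metric
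$$
a^{-1}dt^2+a\,t^2d\theta^2+|dz|^2
$$
is smooth and complete, and its volume is Lebesgue measure. Its Laplacian is $L=d^*Ad$, where $A$ has eigenvalues $a$, $a^{-1}$ and $1$. So \eqref{ell} holds with $b=1$.

Let $\varphi$ be the solution of $\varphi'=\varphi/(at)$ that equals $t^{1/K}$ for $t\ge1$. Then $h=\varphi(t)\cos\theta$ is linear near $t=0$ and satisfies $Lh=0$. Put $p=p_K$, so that $1/K-1=-2/p$. Then $|dh|\ge c\,t^{-2/p}$ for $t\ge1$.

Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$
u_R=\chi(t/R)\,\chi(|z|/R)\,h,\qquad R\ge2 .
$$
This function is supported in a set of measure at most $CR^n$, and it satisfies $|u_R|\le CR^{1/K}$ and $|Lu_R|\le CR^{1/K-2}$. By \eqref{mom},
$$
\|L^{1/2}u_R\|_p^p\le CR^{n-2},\qquad\text{whereas}\qquad\|du_R\|_p^p\ge c\,R^{n-2}\log R .
$$
So $dL^{-1/2}$ is unbounded on $L^p$. By interpolation with $L^2$, it is unbounded on $L^r$ for all $r>p$ as well.
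\end{proof}

\begin{remark}
The exponent $p_K$ cannot be increased on any reference manifold of dimension at least two. Given $r>p_K$, choose $K'\in(1,K)$ with $p_{K'}<r$. On a sufficiently small ball in normal coordinates there is an $A$ satisfying \eqref{ell} whose quadratic form is a constant multiple of the Euclidean form above with $a\equiv K'$. Put $A=I$ elsewhere and $b=1$. Cutting off $t^{1/K'}\cos\theta$ as before, we get a compactly supported $u$ with $u$ and $Lu$ bounded but $du\notin L^r$. By \eqref{mom}, the Riesz transform is unbounded on $L^r$.
\end{remark}

\begin{remark}
Some condition on the reference structure is necessary. The line with measure $(1+|t|)\,dt$, with $K=1$, has Riesz transform unbounded on $L^r$ for every $r>2$ \cite[Theorem 1.1]{HS}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Applications and generalizations}\label{gen}

\subsection{Changes of metric and measure}
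Let $\mu$ be the Riemannian measure of $g$, and let $g'$ be a second metric. Its Laplacian is $b^{-1}d^*Ad$, where $b=\det(g^{-1}g')^{1/2}$, and the eigenvalues of $A$ are $b$ times the reciprocals of the eigenvalues of $g^{-1}g'$. If $\Lambda^{-1}g\le g'\le\Lambda g$, we may take $K=\beta=\Lambda^{n/2}$.

On the graph of a function $\phi$ we have $g'=g+d\phi\otimes d\phi$. Then $b=(1+|d\phi|^2)^{1/2}$, and the eigenvalues of $A$ are $b$ and $b^{-1}$. So if $|d\phi|\le\ell$, we may take $K=\beta=(1+\ell^2)^{1/2}$ in every dimension.

Multiplying the measure by $e^\omega$ corresponds to $b=e^\omega$ and $A=e^\omega I$. If $|\omega|\le\delta$, we may take $K=\beta=e^\delta$. Theorem~\ref{mr} now gives the first two consequences listed in the introduction.

\subsection{Ricci curvature bounded below}

\begin{corollary}
Suppose that $\Ric_\mu\ge-\kappa$, and let $2\le r<p_K$. Then
$$
\|du\|_r\le C(r,K,\beta)\big(\|L^{1/2}u\|_r+\sqrt\kappa\,\|u\|_r\big),\qquad u\in W^{1,2}.
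$$
If in addition $\Delta$ has a positive bottom of spectrum, then $dL^{-1/2}$ is bounded on $L^r$.
\end{corollary}

\begin{proof}
The inequality follows from Theorem~\ref{main} and \eqref{diff}. If the spectrum of $\Delta$ is bounded away from zero, then so is that of $L$. Interpolating between $L^2$ and $L^\infty$, we get $\|e^{-tL}\|_{r\to r}\le e^{-ct}$. Hence $L^{-1/2}$ is bounded on $L^r$.
\end{proof}

\subsection{Local regularity}

\begin{corollary}
Let $A$ be a complex matrix field of distortion at most $K>1$ on an open set $O\subset\R^n$. If $u\in W^{1,2}_{\rm loc}(O)$ solves $\operatorname{div}A\nabla u=0$, then $\nabla u\in L^{p_K,\infty}_{\rm loc}(O)$.
\end{corollary}

\begin{proof}
Extend $A$ by the identity, and take $\kappa=1$ and $\sigma=1$. Suppose that $u\in W^{1,r}_{\rm loc}$ for some $r\ge2$, and let $\chi\in C_c^\infty(O)$ be real. The equation for $\chi u$ reads
$$
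D(\chi u)=\Pi_AF,\qquad F=(uA\nabla\chi,0)+D(\Delta+1)^{-1}(\chi u-A\nabla u\cdot\nabla\chi).
$$
By the Sobolev embedding, $F\in L^2\cap L^{\tilde r}$ with $\tilde r=r(1+1/n)$. Iterating \eqref{strong}, we find that $u\in W^{1,r}_{\rm loc}$ for all $r<p_K$. Now choose $r<p_K<\tilde r$. Then $F\in L^{p_K,1}$, and \eqref{weak} applies.
\end{proof}

\subsection{The Hodge reflection}
We finish with a consequence of Proposition~\ref{level} for the reference manifold itself. Let $P_0$ be the orthogonal projection of $L^2$ one-forms onto the closure of $dW^{1,2}$.

\begin{corollary}\label{refl}
If $\Ric_\mu\ge0$ and $1<r<\infty$, then
$$
\|2P_0-I\|_{r\to r}\le\max(r,r')-1 .
$$
\end{corollary}

\begin{proof}
By duality we may assume $r>2$. Let $\kappa>0$, $\sigma=1$, and $F\in L^2\cap L^r$. Take $E=PF$ and $B=PF-F$, so that $X=|F|$ and $Y=|(2P-I)F|$. By Theorem~\ref{hp} with $A=I$, we have $s\in L^r$. So \eqref{int} applies, and it says that
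$$
\int\big(Y-(r-1)X\big)(X+Y)^{r-1}\,d\mu\le0 .
$$
Burkholder's inequality \cite{Bu} states that, for $X,Y\ge0$ and $r\ge2$,
$$
Y^r-(r-1)^rX^r\le r\Big(1-\frac1r\Big)^{r-1}\big(Y-(r-1)X\big)(X+Y)^{r-1}.
$$
Hence $\|Y\|_r\le(r-1)\|X\|_r$. Finally let $\kappa\to0$, as in the proof of Theorem~\ref{hp}.
\end{proof}

\end{document}
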